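\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[teo]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Pal}{\mathbb P}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title[Parabolic curves along characteristic directions]{Parabolic curves along isolated characteristic directions in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a germ of holomorphic self-map of $\C^n$ tangent to the identity, of order $k+1$. \'Ecalle and Hakim showed that a nondegenerate characteristic direction of $f$ carries $k$ parabolic curves; for degenerate directions a general result was available only when $n=2$. We prove, for every $n$, that each isolated characteristic direction, and more generally each connected component of the set of characteristic directions, carries either a curve of fixed points or $k$ attracting and $k$ repelling parabolic curves. For $n=3$ this already fails for individual non-isolated directions. We prove the analogous theorem for maps fixing a hypersurface pointwise. In place of resolution of singularities and index theorems, we use a degree argument for differential equations over the field of transseries.
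\end{abstract}

\maketitle

\section{Introduction}

According to the Leau--Fatou flower theorem, a germ $z+cz^{k+1}+\cdots$ with $c\ne0$ has $k$ attracting and $k$ repelling petals. In several variables the petals are attached to certain complex directions, and a basic problem is to decide which directions actually carry them.

Let $n\ge2$, and let
\[
f(z)=z+P(z)+O(|z|^{k+2})
\]
be a germ of holomorphic self-map of $\C^n$ at the origin $O$, where $P\not\equiv0$ is homogeneous of degree $k+1\ge2$. We say that $f$ is tangent to the identity, of \emph{order} $k+1$. A \emph{parabolic curve} for $f$ is an injective holomorphic map $\varphi\colon\Delta\to\C^n$ such that:

(i) $\Delta\subset\C$ is a simply connected domain having $0$ on its boundary;

(ii) $\varphi(\zeta)\to O$ as $\zeta\to0$;

(iii) $f$ maps $\varphi(\Delta)$ into itself, and its iterates converge to $O$ there.

\noindent The curve is \emph{tangent} to $[v]\in\Pal^{n-1}$ if $[\varphi(\zeta)]\to[v]$ as $\zeta\to 0$.

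A direction $[v]$ is \emph{characteristic} if $P(v)\in\C v$, and \emph{degenerate} if $P(v)=0$. The characteristic directions form a nonempty algebraic set $\Char(f)\subset\Pal^{n-1}$. If an orbit converges to $O$ tangentially to $[v]$, then $[v]$ is characteristic \cite[Proposition 2.3]{Ha}. The first result in the opposite direction is the following.

\begin{teo}[\'Ecalle \cite{E}; Hakim \cite{Ha}]
Every nondegenerate characteristic direction is tangent to at least $k$ parabolic curves.
\end{teo}

Degenerate directions have been studied mainly for $n=2$. When $O$ is an isolated fixed point, Abate \cite{Ab} proved that some characteristic direction is tangent to $k$ parabolic curves, using blow-ups and a residual index. Molino \cite{Mo} obtained parabolic curves along every direction with nonzero index satisfying a regularity condition, and Vivas \cite{V} constructed open attracting domains along further degenerate directions. Building on \cite{V} and \cite{LRRS}, L\'opez-Hernanz and Rosas removed all the additional hypotheses; see \cite{LH} for a survey.

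\begin{teo}[L\'opez-Hernanz, Rosas \cite{LR}]\label{LR}
Let $n=2$ and $[v]\in\Char(f)$. Either a curve of fixed points is tangent to $[v]$, or there are $k$ parabolic curves or attracting domains whose orbits are tangent to $[v]$, and at least one of them is or contains a parabolic curve.
\end{teo}

These proofs rest on the reduction of singularities of plane vector fields and on the Camacho--Sad theorem. The latter is false in dimension three \cite{GL}, and $f$ may have no formal invariant curve \cite{AT}. Accordingly, results for $n\ge3$ have assumed some extra structure, such as a formal invariant curve \cite{LRSV} or a reduced form \cite{Mor}. Even explicit maps have resisted these methods.

\begin{example}\label{exMR}
Mongodi and Ruggiero \cite{MR} studied the germs of $\C^3$ with
\[
P(z)=\bigl(z_2z_3(z_2-z_3),\ z_1(z_1^2-z_3^2),\ z_1z_3(z_2-z_3)\bigr).
\]
There are five characteristic directions, all degenerate. For generic higher order terms they found formal invariant curves, and hence attracting invariant manifolds, along four of them. The fifth direction was left open.
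\end{example}

Our parabolic curves come with a Fatou coordinate. By a \emph{petal} for $f$ we mean an injective holomorphic map $\varphi\colon\Omega\to\C^n\setminus\{O\}$ such that
\[
\varphi(t+1)=f(\varphi(t)),\qquad \varphi(t)\to O\quad\text{as $t\to\infty$ in $\Omega$},
\]
where $\Omega$ is a convex domain in the right half-plane which meets every horizontal line and satisfies $\Omega+1\subset\Omega$. Then $\zeta\mapsto\varphi(1/\zeta)$ is a parabolic curve, and its space of orbits is the whole cylinder $\C/\Z$. Here is our main result.

\begin{teo}\label{main}
Let $f$ be a germ of holomorphic self-map of $\C^n$ tangent to the identity, of order $k+1$, and let $Z$ be a connected component of $\Char(f)$. Then at least one of the following holds.
\begin{enumerate}
\item An analytic curve of fixed points is tangent at $O$ to a direction in $Z$.
\item There are a unit vector $v$ with $[v]\in Z$, a number $\gamma\in(0,1/k]$, and maps $\varphi_0,\dots,\varphi_{2k-1}$ with pairwise disjoint images, such that $\varphi_j$ is a petal for $f$ if $j$ is even, a petal for $f^{-1}$ if $j$ is odd, and
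\[
\varphi_j(t)/|\varphi_j(t)|\longrightarrow e^{i\pi\gamma j}v\qquad\text{as }t\to\infty.
\]
\end{enumerate}
If $n=2$, the same holds with $Z$ any single characteristic direction.
\end{teo}

\begin{cor}\label{cormain}
Assume that $O$ is an isolated fixed point of $f$. Then every isolated characteristic direction, degenerate or not, is tangent to at least $k$ parabolic curves, which approach $O$ along distinct real half-lines. In all, $f$ has at least $k$ parabolic curves for each connected component of $\Char(f)$.
\end{cor}

Thus, when the fixed point in Example \ref{exMR} is isolated, each of the five directions carries two parabolic curves. For $n=2$ we obtain $k$ parabolic curves where Theorem \ref{LR} guarantees one. For $n=3$, connected components can no longer be replaced by points.

\begin{example}
The origin is an isolated fixed point of
\[
f(z)=(z_1+z_2^3,\ z_2+z_1^4,\ z_3+z_3^2),
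\]
and the line $Z=\{z_3=0\}$ is a connected component of $\Char(f)$. An orbit tangent to $[a:b:0]$ projects to an orbit of $(z_1+z_2^3,z_2+z_1^4)$ tangent to $[a:b]$. The only characteristic direction of this plane map is $[1:0]$. Hence $[1:0:0]$ is the only point of $Z$ to which an orbit can be tangent.
\end{example}

The method also applies to maps which fix a smooth hypersurface pointwise and are tangential to it in the sense of \cite{ABT}. In adapted coordinates $(x,u)\in\C\times\C^{n-1}$ the result reads as follows.

\begin{teo}\label{hyp}
Let $f(x,u)=\bigl(x+x^{r+1}A(x,u),\,u+x^rB(x,u)\bigr)$, where $r\ge1$ and $u=0$ is an isolated zero of $B(0,\cdot)$. Assume that every curve of fixed points through $O$ lies in $\{x=0\}$. Then there are $\theta\in\R$, $\gamma\in(0,1/r]$ and, for $0\le j<2r$, a petal for $f^{(-1)^j}$ whose first coordinate is injective, never vanishes, and has argument tending to $\theta+\pi\gamma j$.
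\end{teo}

This extends \cite[Theorem 1.6]{Mo} to all dimensions, with no condition on the index or on the pure order. For $n=2$ those two conditions were removed in \cite{LR}.

The proofs have two parts. First we solve a truncation $z'=X(z)$ of the infinitesimal generator of $f$ in the field $\T$ of transseries. The derivation of $\T$ cannot be inserted in a degree argument, but it satisfies many closed convex constraints, and finitely many of these define a multivalued map to which degree theory applies. The model completeness theorem of Aschenbrenner, van den Dries and van der Hoeven \cite{ADH} then gives an exact solution. In the second part we correct this solution to a petal for $f$. The loss in the linear estimates depends only on $n$, so the order of truncation can be fixed in advance.

The use of the infinitesimal generator follows \cite{BCL}, and approximate solutions involving logarithms already occur in \cite{Ha} and \cite{Mo}. Brunella \cite{Br} used a topological argument, after resolution of singularities, to find trajectories of real vector fields in dimension three. For a single equation over transseries there is van der Hoeven's intermediate value theorem \cite{H1}, of which Proposition \ref{trap} can be viewed as an analogue for systems. The degree of convex-valued maps is handled as in \cite{CL}.

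\section{Blow-up}

Write $z=(x,u)\in\C\times\C^{n-1}$, and let $r\ge1$. We say that a germ $f$, or a holomorphic vector field $X$, has \emph{type} $r$ if
\[
f=(x+x^{r+1}A,\ u+x^rB),\qquad X=(x^{r+1}a,\ x^rb),
\]
with $A,B,a,b$ holomorphic and $B(O)=b(O)=0$. Suppose that $f$ has order $k+1$ and that $[1:0:\dots:0]$ is characteristic. Then the lift of $f$ to the chart $(x,u)\mapsto(x,xu)$ of the blow-up of $O$ has type $k$, and $B(0,u)$ has components $P_j(1,u)-u_jP_1(1,u)$, $2\le j\le n$. Likewise, a polynomial vector field with lowest term $P$ lifts to a polynomial vector field of type $k$.

We denote by $\exp X$ the time-one map of $X$. If $X$ vanishes to order at least two at $O$, then near $O$
\begin{equation}\label{flow}
|\exp X(z)-z|\le2|X(z)|.
\end{equation}
For $f$ tangent to the identity, the operator $f^*-\id$ raises the order of vanishing at $O$. So the series $\log f^*$ converges formally to a derivation, the \emph{infinitesimal generator} of $f$, whose lowest term is $P$. Its Taylor polynomial $X$ of degree $N$ satisfies
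\begin{equation}\label{gen1}
f-\exp X=O(|z|^{N+1}).
\end{equation}
If $f$ has type $r$, then $f^*-\id$ maps the ideal $(x^j)$ into $(x^{j+r})$, and the series converges in $\C\{u\}[[x]]$. Truncating in $x$, we get for every $N$ a holomorphic vector field $\tilde X=(x^{r+1}\tilde a,x^r\tilde b)$ of type $r$ such that
\begin{equation}\label{gen2}
f-\exp\tilde X=O(x^{N+r+1}).
\end{equation}

We shall also use the fact that every line in the tangent cone of an analytic germ is tangent to an analytic curve contained in the germ. To see this, take a curve in the strict transform through the corresponding point of the exceptional divisor.

\section{Transseries}

Let $\T$ be the field of real logarithmic-exponential transseries in a variable $t>\R$; see \cite[Appendix A]{ADH}. It is a real closed ordered differential field with constants $\R$ and $t'=1$, closed under exponentials, logarithms of positive elements, and primitives. Its elements are series $\sum c_{\mathfrak m}\mathfrak m$ of monomials. They are differentiated term by term, and the coefficients of a given series may be changed arbitrarily. Every monomial has the form
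\begin{equation}\label{mono}
\ell_l^{\,c}\,e^{g},\qquad c\in\R,\quad l\ge1,\quad \ell_1=\log t,\quad \ell_{j+1}=\log\ell_j,
\end{equation}
where $g$ is either zero or a series of infinitely large monomials of the same form and of smaller exponential height.

A \emph{pre-$H$-field} is an ordered differential field $K$ with a convex valuation ring $\mathcal O$, with maximal ideal $\mathfrak o$, such that:
\begin{enumerate}
\item[(H1)] if $g>\mathcal O$, then $g'>0$;
\item[(H2)] if $h\in\mathcal O$ and $0\ne g\in\mathfrak o$, then $g'\neq0$ and $h'g/g'\in\mathfrak o$.
\end{enumerate}
The field $\T$ with its ring of bounded elements is an example. We need three known results.

\begin{teo}[{\cite[\S\S10.5, 14.5, 15.0, 16.2]{ADH}}]\label{ec}
A finite system of algebraic differential equations and inequalities over $\T$ which has a solution in a pre-$H$-field extension of $\T$ has a solution in $\T$.
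\end{teo}

Indeed, every pre-$H$-field embeds in an $\omega$-free newtonian Liouville closed $H$-field, the theory of these fields is model complete, and $\T$ is one of them.

\begin{teo}[{\cite[\S14.5]{ADH}}]\label{split}
Every linear differential operator of positive order over $\T[i]$ is a product of operators of order one.
\end{teo}

\begin{teo}[{\cite[\S7]{AD}}]\label{hardy}
The ordered differential field $\T$ is isomorphic over $\R$ to a Hardy field, that is, to a differential field of germs of real functions at $+\infty$. The germs can be taken analytic.
\end{teo}

Only differentially algebraic transseries need to be evaluated at real points below, and for these the realization in a Hardy field goes back to van der Hoeven \cite{H2}.

We identify $\T$ with such a Hardy field, translated so that $t$ is the identity germ. Every element of $\T$ is then eventually monotone and of constant sign. L'Hospital's rule holds in the following form: if $w\neq0$ tends to $0$ or to $\infty$, then $y=o(w)$ implies $y'=o(w')$, and $y=O(w)$ implies $y'=O(w')$. Taking $w=\log t$ gives
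\begin{equation}\label{bounded}
y=O(1)\quad\Longrightarrow\quad y'=o(1/t).
\end{equation}
We say that a scalar or vector $y$ over $\T[i]$ has \emph{exponent} $\gamma\in\R$ if $|y|=t^{-\gamma+o(1)}$. Any $y$ such that $|y|$ lies between two powers of $t$ has an exponent. Applying the rule to $\log|y|+\gamma\log t$ and to $y/|y|$, we then get
\begin{equation}\label{radial}
ty'=-\gamma y+o(|y|).
\end{equation}

\begin{lemma}\label{rot}
There is a $\C$-algebra endomorphism $\sigma$ of the ring of bounded elements of $\T[i]$ such that $(\sigma y)'=-\sigma(y')$ and $\sigma y=O(y)$, and such that $\sigma y\sim e^{i\pi\gamma}y$ if $y$ has exponent $\gamma$.
\end{lemma}

\begin{proof}
For a bounded monomial $\mathfrak m$, put $\chi(\mathfrak m)=e^{i\pi\gamma}$ if $\mathfrak m$ has exponent $\gamma$, and $\chi(\mathfrak m)=0$ if $\mathfrak m$ is smaller than every power of $t$. Since $\chi$ is multiplicative,
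\[
\sigma\Bigl(\sum c_{\mathfrak m}\mathfrak m\Bigr)=\sum\chi(\mathfrak m)c_{\mathfrak m}\mathfrak m
\]
is an endomorphism, and it has the last two properties.

We claim that if a monomial $\mathfrak n$ has exponent $0$, then so do all monomials of $t\mathfrak n'$. Write $\mathfrak n$ as in \eqref{mono}. Then $g=o(\log t)$, so the monomials of $g$ lie between $1$ and $\log t$ and have exponent $0$. As $t\mathfrak n'=\mathfrak n\,\bigl(c/(\ell_1\cdots\ell_l)+tg'\bigr)$, the claim follows by induction on the height.

Consequently, if $\mathfrak m=t^{-\gamma}\mathfrak n$ has exponent $\gamma$, all monomials of $\mathfrak m'$ have exponent $\gamma+1$. If $\mathfrak m$ is smaller than every power of $t$, so is $\mathfrak m'$. In both cases $\sigma(\mathfrak m')=-\chi(\mathfrak m)\mathfrak m'$.
\end{proof}

The next lemma is a version of Perron's unitary triangularization.

\begin{lemma}\label{tri}
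For every square matrix $J$ over $\T[i]$ there is a unitary matrix $U$ over $\T[i]$ such that $U^{-1}JU-U^{-1}U'$ is upper triangular.
\end{lemma}

\begin{proof}
A cyclic vector reduces $y'=Jy$ to a scalar equation. By Theorem \ref{split}, some substitution $y=S\eta$ with $S$ invertible over $\T[i]$ makes the system upper triangular. Since $\T$ is real closed, the Gram--Schmidt process gives $S=UR$ with $U$ unitary and $R$ upper triangular. The system satisfied by $U^{-1}y=R\eta$ is again upper triangular.
\end{proof}

\section{Degree}

For a subset $\mathcal E$ of a product, $\mathcal E(y)$ denotes its fibre over $y$. Call $\mathcal E\subset\T^d\times\T^d$ \emph{admissible} if it is closed and semialgebraic, its fibres are convex, and $y'\in\mathcal E(y)$ for all $y\in\T^d$. Finite intersections of admissible sets are admissible.

\begin{prop}\label{crit}
Let $X\colon\R^d\to\R^d$ be polynomial and let $D\subset\T^d$ be semialgebraic. Suppose that for every admissible $\mathcal E$ there is $y\in D$ with $X(y)\in\mathcal E(y)$. Then $y'=X(y)$ has a solution in $D$.
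\end{prop}

\begin{proof}
For a rational function $g\in\T(Y_1,\dots,Y_d)$, let $g^\partial$ be its derivative when the $Y_j$ are treated as constants, and put
\[
\dot g(y,\eta)=g^\partial(y)+\sum_j\eta_j\frac{\partial g}{\partial Y_j}(y).
\]
This is affine in $\eta$, and $g(y)'=\dot g(y,y')$. For polynomials $g_1,g_2$ over $\T$ with $g_2\ne0$, for $g=g_1/g_2$, and for $a\in\T$ with $a>\R$, consider the following conditions on $(y,\eta)$:
\begin{align}
|g_1(y)|<1/t\ &\Longrightarrow\ \dot g_1(y,\eta)^2\le|g_1(y)|,\label{c1}\\
g_2(y)\ne0\text{ and }g(y)>2a\ &\Longrightarrow\ \dot g(y,\eta)\ge a'.\label{c2}
\end{align}
Each defines a closed semialgebraic set with convex fibres. Both hold for $\eta=y'$: the first because $\sqrt{|g_1(y)|}$ is then bounded and has infinitesimal derivative, the second because $g(y)-a>\R$ has positive derivative. So these sets are admissible.

By the hypothesis and the compactness theorem, some ordered field extension of $\T$ contains a point $y_*$ which satisfies the inequalities defining $D$ and is such that $(y_*,X(y_*))$ satisfies all the conditions \eqref{c1} and \eqref{c2}. By \eqref{c1}, the ideal of polynomials vanishing at $y_*$ is stable under the derivation $g\mapsto\dot g(Y,X(Y))$. Hence the derivation of $\T$ extends to the ordered field $K=\T(y_*)$, with $y_*'=X(y_*)$.

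Let $\mathcal O$ be the set of $g\in K$ such that $|g|<a$ for all $a\in\T$ with $a>\R$. It is a convex subring, and thus a valuation ring, and it meets $\T$ in the bounded elements. If $g>\mathcal O$, then $g>2a$ for some $a\in\T$ with $a>\R$, and \eqref{c2} gives $g'\ge a'>0$. This is (H1).

To check (H2), let $h\in\mathcal O$ and $0\neq g\in\mathfrak o$. Choose $a\in\T$ with $a>\R$ and $1/|g|\ge a^2$, and put $b=\sqrt{\log a}$. Applying (H1) to $1/(a|g|)$ and to $b\pm h$, we get
\[
-g'/g>a'/a>0,\qquad |h'|<b'=\frac{a'}{2ab}.
\]
Thus $|h'g/g'|<1/(2b)\in\mathfrak o$. So $K$ is a pre-$H$-field extension of $\T$, and Theorem \ref{ec} applies.
\end{proof}

From now on we identify $\C^n$ with $\R^{2n}$. Let $D_t\subset\C^n$ and $G_t\subset D_t\times\C^n$ be semialgebraic families depending on a real parameter $t$. Reading their defining formulas in $\T$, with $t$ the variable of $\T$, gives sets $D\subset\T[i]^n$ and $G\subset D\times\T[i]^n$.

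\begin{prop}\label{trap}
Let $X$ be a holomorphic polynomial vector field on $\C^n$. Assume that $z'\in G(z)$ for all $z\in D$, and that for all large real $t$:
\begin{enumerate}
\item[(a)] $D_t$ and $G_t$ are compact, and the fibres of $G_t$ are convex;
\item[(b)] $X(z)\notin G_t(z)$ for $z\in\partial D_t$;
\item[(c)] there is a complex linear map $\xi$ such that $\xi(z)\in G_t(z)$ on $D_t$ and $X-\xi$ has a zero in $D_t$.
\end{enumerate}
Then $z'=X(z)$ has a solution in $D$.
\end{prop}

\begin{proof}
Fix a large real $t$, and let $H\subset G_t$ be a closed set with nonempty convex fibres over $D_t$. We claim that $X(z)\in H(z)$ for some $z\in D_t$.

The holomorphic map $X-\xi$ has a zero in $D_t$ and none on $\partial D_t$, so its Brouwer degree on the interior of $D_t$ is positive. For $j\ge1$, cover $D_t$ by finitely many balls of radius $1/j$ centred at points $c\in D_t$. Choose $\eta_c\in H(c)$ and a subordinate partition of unity $(\rho_c)$, and put $\xi_j=\sum\rho_c\eta_c$.

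Since $H$ is compact, $H(c)$ lies in any given convex neighbourhood of $H(z)$ once $c$ is close to $z$. So if $z_j\to z$, all limit points of $\xi_j(z_j)$ belong to $H(z)$. By (b) and the convexity of $G_t(z)$, it follows that for large $j$ the segment from $\xi(z)$ to $\xi_j(z)$ misses $X(z)$ for all $z\in\partial D_t$. Hence $X-\xi_j$ has positive degree and vanishes at some $z_j\in D_t$. Any limit point of $(z_j)$ proves the claim.

When $H$ ranges over a fixed semialgebraic family, the claim for all large $t$ is a first-order statement about $\R$. By Tarski's principle it holds in the real closed field $\T$. If $\mathcal E$ is admissible, the fibres of $\mathcal E\cap G$ over $D$ are nonempty, since they contain $z'$. So the claim applies to $H=\mathcal E\cap G$, and Proposition \ref{crit} concludes the proof.
\end{proof}

We first apply this in a cone around $Z$. Condition (c) will come from the next lemma.

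\begin{lemma}\label{polar}
Let $X$ be a holomorphic vector field with lowest term $P$, and let $Z$ be a connected component of $\Char(f)$. Then the set $\{z:X(z)\wedge z=0\}$ contains an analytic curve through $O$ tangent to a direction in $Z$.
\end{lemma}

\begin{proof}
Choose an open set $\mathcal U\supset Z$ with $\overline{\mathcal U}\cap\Char(f)=Z$, and put
\[
\Gamma=\{z:0<|z|\le\rho,\ [z]\in\overline{\mathcal U}\}.
\]
For small $\rho$ we have $|X(z)\wedge z|\ge c|z|^{k+2}$, with $c>0$, at the points of $\Gamma$ with $[z]\in\partial\mathcal U$. The tangent directions of $\{X\wedge z=0\}$ are characteristic. So if the lemma fails, we can take $\rho$ so small that $X\wedge z$ has no zero in $\Gamma$.

We may assume that $[1:0:\dots:0]\in Z$. Put
\[
X_\varepsilon=X+\varepsilon z_1^k(0,z_2,\dots,z_n),\qquad \mathcal C=\{z:X_\varepsilon(z)\wedge z=0\}.
\]
For small $\varepsilon$, the set $\mathcal C$ has no point in $\Gamma$ with $|z|=\rho$ or $[z]\in\partial\mathcal U$. In the chart $z=(x,xu)$, for $x\ne0$, it is given by $n-1$ equations of the form $B(0,u)+\varepsilon u+O(x)=0$. For small $\varepsilon\ne0$ their differential in $u$ at the origin is invertible, and the implicit function theorem shows that $\mathcal C\cap\Gamma\ne\emptyset$.

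Hence $|z|^2$ attains its maximum on $\mathcal C\cap\Gamma$ at an interior point of $\Gamma$. Near this point $\mathcal C$ is defined by $n-1$ equations, so it contains a curve through the point. This contradicts the maximum principle.
\end{proof}

\begin{prop}\label{cone}
Let $f$ and $Z$ be as in Theorem \ref{main}, with $Z$ a connected component, and assume that (1) fails. There is an integer $L$ with the following property. If $X$ is a Taylor polynomial of degree at least $L$ of the infinitesimal generator, then $z'=X(z)$ has a solution $p\in\T[i]^n$ of exponent $\gamma\ge1/L$ such that $[p]$ tends to a point of $Z$.
\end{prop}

\begin{proof}
Choose a semialgebraic open set $\mathcal U\supset Z$ whose closure meets neither $\Char(f)\setminus Z$ nor the projectivized tangent cone of the fixed point set. By the \L ojasiewicz inequality there is $L\geq k+1$ such that $|f(z)-z|\ge|z|^L$ for small $z$ with $[z]\in\overline{\mathcal U}$. By \eqref{flow} and \eqref{gen1}, for such $z$ we have
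\begin{equation}\label{loj}
|z|^L/3\le|X(z)|\le C|z|^2.
\end{equation}
Moreover, $|X(z)\wedge z|\ge c|X(z)||z|$ for small $z$ with $[z]\in\partial\mathcal U$, where $c>0$. Put $\alpha=1/L$, choose $\varepsilon\in(0,\alpha)$ with $\varepsilon/(\alpha-\varepsilon)<c$, and define
\begin{align*}
D_t&=\{z:t^{-2}\le|z|\le t^{-\alpha},\ [z]\in\overline{\mathcal U}\},\\
G_t(z)&=\{\eta:|t\eta+\gamma z|\le\varepsilon|z|\text{ for some }\gamma\in[\alpha,2]\}.
\end{align*}
Condition (a) of Proposition \ref{trap} is clear, and $z'\in G(z)$ on $D$ by \eqref{radial}.

If $X(z)\in G_t(z)$, then
\begin{equation}\label{size}
(\alpha-\varepsilon)|z|\le t|X(z)|\le3|z|,\qquad t|X(z)\wedge z|\le\varepsilon|z|^2.
\end{equation}
By the choice of $\varepsilon$, this excludes $[z]\in\partial\mathcal U$. Together with \eqref{loj} it gives $c_1t^{-1}\le|z|\le c_2t^{-1/(L-1)}$ with $c_1,c_2>0$, so $t^{-2}<|z|<t^{-\alpha}$ for large $t$. This proves (b).

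Take $\xi(z)=-z/t$. Along a parametrization $z(\zeta)$ of the curve of Lemma \ref{polar} we have $X(z(\zeta))=\lambda(\zeta)z(\zeta)$. By \eqref{loj}, $\lambda$ is holomorphic, $\lambda(0)=0$ and $\lambda\not\equiv0$. So for large $t$ it takes the value $-1/t$ near $0$. The corresponding point is a zero of $X-\xi$. It satisfies \eqref{size}, and therefore lies in $D_t$. This proves (c).

We obtain a solution $p\in D$. It has an exponent $\gamma\ge\alpha$, and $p/|p|$ tends to a vector $v$ with $[v]\in\overline{\mathcal U}$. By \eqref{radial}, $X(p)\wedge p=o(|X(p)||p|)=o(|p|^{k+2})$. Hence $P(v)\wedge v=0$, and $[v]\in Z$.
\end{proof}

\begin{prop}\label{box}
Let $f$ be as in Theorem \ref{hyp}. There is an integer $L$ with the following property. Let $N\ge L$, let $\tilde X$ be as in \eqref{gen2}, let $a,b$ be the Taylor polynomials of degree $N$ of $\tilde a,\tilde b$, and put $X=(x^{r+1}a,x^rb)$. Then $z'=X(z)$ has a solution $p\in\T[i]^n$ tending to $O$ such that $p_1$ has exponent $\gamma\ge1/(r+L+1)$ and $|p|^L=O(1/\tau)$, where $\tau$ is a primitive of $|p_1|^r$.
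\end{prop}

\begin{proof}
By hypothesis $O$ is an isolated zero of $(xA,B)$. So $|xA|+|B|\ge|z|^L$ near $O$ for some $L\ge2$. By \eqref{flow} and \eqref{gen2}, there are $c,\rho>0$ such that
\begin{equation}\label{loj2}
|xa|+|b|\ge c|z|^L\qquad\text{for }|z|\le2\rho.
\end{equation}
Put $\alpha=1/(r+L+1)$, and for a small $\varepsilon>0$ define
\begin{align*}
D_t&=\{(x,u):t^{-2}\le|x|\le t^{-\alpha},\ |u|\le\rho\},\\
G_t(x,u)&=\{(\eta_1,\eta_2):|t\eta_2|\le\varepsilon,\ |t\eta_1+\gamma x|\le\varepsilon|x|\text{ for some }\gamma\in[\alpha,2]\},
\end{align*}
where $(\eta_1,\eta_2)\in\C\times\C^{n-1}$. Again (a) is clear, and $z'\in G(z)$ on $D$ by \eqref{bounded} and \eqref{radial}.

If $X(z)\in G_t(z)$, then
\begin{equation}\label{size2}
\alpha-\varepsilon\le t|x^ra|\le3,\qquad t|x^rb|\le\varepsilon.
\end{equation}
For $|u|=\rho$ the function $|b|$ is bounded below when $x$ is small, and $|a|$ is bounded above. So \eqref{size2} excludes $|u|=\rho$ if $\varepsilon$ is small. Together with \eqref{loj2} it gives $c_1t^{-1}\le|x|\le c_2t^{-1/(r+L)}$. This proves (b).

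Take $\xi(x,u)=(-x/t,0)$. The set $\{b=0\}$ is defined by $n-1$ equations, so it contains a curve through $O$. By \eqref{loj2}, the function $x^ra$ does not vanish identically on this curve, so for large $t$ it takes the value $-1/t$ there, near $O$. The corresponding point is a zero of $X-\xi$ satisfying \eqref{size2}, and (c) follows.

We obtain a solution $p\in D$. By \eqref{radial} and \eqref{bounded}, $tp_1^ra(p)\to-\gamma\neq0$ and $tp_1^rb(p)\to0$. Hence $b(p)\to0$, and $p\to O$ by \eqref{loj2}. Also $1/t=O(\tau')$, so $\tau\to\infty$. Finally, let $\varrho=|p|$. L'Hospital's rule gives $|p'|=O(\varrho')$, so \eqref{loj2} yields $-\varrho'\ge c_3\tau'\varrho^L$ with $c_3>0$. Integrating, we get $\varrho^{L-1}=O(1/\tau)$.
\end{proof}

\section{Dynamics}

We now turn transseries solutions into petals. Complex time is written $t=s+iy$, and elements of $\T$ appearing in estimates are evaluated at $s$. Given $\tau\in\T$ with $\tau\to\infty$ and $\tau'\to0$, we work on a half-line $s>s_0>0$ on which $\tau$ is increasing and concave. For large $T$ put
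\[
\Omega_T=\{s+iy:\ s>s_0,\ \tau(s)>T\cosh y\}.
\]
This is a convex domain which meets every horizontal line, and $\Omega_T+1\subset\Omega_T$. On it we have $\tau>T$ and $|y|\le\log\tau$. In this section constants never depend on $T$.

\begin{lemma}\label{scalar}
Let $\omega,\beta\in\T$, with $\omega>0$, $\omega'/\omega=O(\tau')$ and $\beta=O(\tau')$. Let $d$ be holomorphic on some $\Omega_{T_0}$, with $|d(t)|$ comparable to $\exp\int^s\beta$. Then for all large $T$ there is a linear operator which assigns to each holomorphic $h$ on $\Omega_T$ with $|h|\le\tau'\tau^{-3}\omega$ a holomorphic solution of
\[
\delta(t+1)-\frac{d(t+1)}{d(t)}\,\delta(t)=h(t)
\]
satisfying $|\delta|\le C\omega$ on $\Omega_T$.
\end{lemma}

\begin{proof}
Put $H(t)=h(t)/d(t+1)$ and $E=\omega\tau^{-1}\exp(-\int^s\beta)$. Then
\[
|H|\le C\tau'\tau^{-2}E,\qquad E'/E=O(\tau').
\]
It is enough to solve $c(t+1)-c(t)=H(t)$ linearly in $H$, with $|c|\le C\tau E$, and to put $\delta=dc$. Since $\tau'\tau^{-2}$ is decreasing and integrable, its sums along progressions of step one are uniformly bounded.

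Write $\log E=g(\log\tau)$. As $g'(\log\tau)=\tau E'/(\tau'E)$ belongs to $\T$, the function $g'$ is eventually monotone and of constant sign. If $g'\le0$, then $E$ is nonincreasing, and we take $c(t)=-\sum_{j\ge0}H(t+j)$.

Suppose that $g'>0$. On some half-line $\ell\ge\ell_0\geq0$ there is a convex increasing $C^1$ function $\hat g$ with $g(\ell)\le\hat g(\ell)\le g(\ell)+\ell$. Indeed, if $g'$ is nondecreasing we take $\hat g=g$. Otherwise $g'$ decreases to a finite limit, and we take the tangent line at a point $\ell_0$ beyond which $g'$ varies by less than $1$. For large $T$, the function
\[
\Psi(y)=\hat g\bigl(\log(T\cosh y)\bigr)
\]
is convex on $\R$, and $e^{\Psi(y)}\le\tau E$ on $\Omega_T$.

Fix a smooth function $\chi_0\colon\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and put $\chi(t)=\chi_0(\tau(s)-T\cosh y)$. Extend $\chi H$ by zero outside $\Omega_T$, and define on $\Omega_T$ the locally finite sum
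\[
c_0(t)=\sum_{j\ge1}(\chi H)(t-j)-\sum_{j\ge0}\bigl((1-\chi)H\bigr)(t+j).
\]
Then $c_0(t+1)-c_0(t)=H(t)$. The function $E$ is increasing, and it changes by a bounded factor when $\tau$ changes by at most $2$. Hence $|c_0|\le CE$.

It remains to make $c_0$ holomorphic. The function
\[
Q(t)=\bar\partial c_0(t)=\sum_{j\in\Z}(H\bar\partial\chi)(t+j)
\]
extends to a $1$-periodic function on $\C$. Only the indices $j$ with $1\le\tau(s+j)-T\cosh y\le2$ contribute. For these, $|\bar\partial\chi|\le CT\cosh y$, and the sum of the numbers $\tau'(s+j)$ is at most $2$. Therefore
\[
|Q(t)|\le Ce^{\Psi(y)}/\cosh y.
\]
For $j\in\Z$, the $1$-periodic kernel $K_j(w)=2ie^{-2\pi ijw}/(e^{2\pi iw}-1)$ has residue $1/\pi$ at the integers. It satisfies
\[
|K_j(w)|\le C\Bigl(1+\frac1{\dist(w,\Z)}\Bigr)e^{\kappa\im w}\qquad\text{for all }\kappa\in[2\pi j,2\pi(j+1)],
\]
with an absolute constant $C$. Let $j(\zeta)$ be the integer part of $\Psi'(\im\zeta)/2\pi$, and put
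\[
c_1(t)=\int_{0\le\re\zeta<1}K_{j(\zeta)}(t-\zeta)\,Q(\zeta)\,dA(\zeta),
\]
where $dA$ is area measure. By convexity, $\Psi(\im\zeta)+\Psi'(\im\zeta)(y-\im\zeta)\le\Psi(y)$. So the integral converges absolutely and $|c_1|\le Ce^{\Psi(y)}$. Moreover, $c_1$ is $1$-periodic and $\bar\partial c_1=Q$. Thus $c=c_0-c_1$ is the required holomorphic solution.
\end{proof}

For the rest of the paper we put $m=3n+1$.

\begin{prop}\label{petal}
Let $f$, $X=(x^{r+1}a,x^rb)$ and $\tilde X=(x^{r+1}\tilde a,x^r\tilde b)$ have type $r$, with $X$ polynomial. Let $p\in\T[i]^n$ be a solution of $z'=X(z)$ tending to $O$, with $p_1$ of exponent $\gamma>0$, and let $\tau$ be a primitive of $|p_1|^r$. Assume that for some integer $N>2m/\gamma$:
\begin{enumerate}
\item[(i)] $f-\exp\tilde X=O(x^{N+r+1})$;
\item[(ii)] either $\tilde X=X$, or $(\tilde a-a,\tilde b-b)=O(|z|^{N+1})$ and $|p|^N=O(\tau^{-2m})$.
\end{enumerate}
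Then the conclusion of Theorem \ref{hyp} holds with this $\gamma$ and with $\theta=\lim\arg p_1$.
\end{prop}

\begin{proof}
By \eqref{radial}, $p_1^ra(p)\sim-\gamma/t$. Since $\tau'=t^{-r\gamma+o(1)}$, we get $\gamma\le1/r$ and
\[
1/t=O(\tau'),\qquad\tau\to\infty,\qquad\tau\le t,\qquad\tau'\log\tau\to0.
\]
By Lemma \ref{rot}, $\sigma^jp$ solves $z'=(-1)^jX(z)$, it is $O(|p|)$, and $\sigma^jp_1\sim e^{i\pi\gamma j}p_1$. So the hypotheses also hold for $f^{(-1)^j}$, $(-1)^jX$, $(-1)^j\tilde X$ and $\sigma^jp$. It therefore suffices to construct the petal with $j=0$.

We use the coordinates $(\log x,u)$, in which $f$, $X$, $\tilde X$, $p$ become $F$, $Y=x^r(a,b)$, $\tilde Y=x^r(\tilde a,\tilde b)$, $q$. The maps $F-\id$, $Y$, $\tilde Y$ and their derivatives are $O(x^r)$. The map $F-\exp\tilde Y$ and its derivatives are $O(x^{N+r})$. By (ii),
\begin{equation}\label{close}
|(\tilde Y-Y)(q)|+\|D(\tilde Y-Y)(q)\|=O(\tau'\tau^{-2m}).
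\end{equation}

The matrix $DY(q)$ has entries in $\T[i]$ and is $O(\tau')$. Let $U$ be given by Lemma \ref{tri} for $J=DY(q)$. By \eqref{bounded}, the triangular matrix $\Lambda=U^{-1}DY(q)U-U^{-1}U'$ is also $O(\tau')$. Call its diagonal entries $\lambda_1,\dots,\lambda_n$. The equation $\delta'=DY(q)\delta$ then has a fundamental matrix $\Phi=U\Theta$, where $\Theta$ is upper triangular with diagonal entries $\exp\int\lambda_j$.

\smallskip
\emph{Step 1: a trajectory of $\tilde Y$.} We claim that on a real half-line $[s_1,\infty)$ there is a trajectory $\tilde q$ of $\tilde Y$ with
\begin{equation}\label{qq}
\tilde q-q=O(\tau^{-m}).
\end{equation}
Consider first a scalar equation $\delta'=\lambda_j\delta+h$ with $|h|\le\tau'\tau^{-l-2}$, and put $d=\exp\int\lambda_j$. The function $\tau^{-l}/|d|$ has its logarithmic derivative in $\T$, so it is eventually monotone. Take $\delta=d\int h/d$, integrating from $s_1$ if this function increases and from $\infty$ otherwise. Then $|\delta|\le\tau^{-l}$ when $s_1$ is large. Solving the triangular system from the last row upwards, we get a linear operator $S_0$ which assigns to $h$ with $|h|\le\tau'\tau^{-m-2n}$ a solution of $\delta'=DY(q)\delta+h$ with $|\delta|\le C\tau^{-m}$. The constant does not depend on $s_1$.

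Put $R_0(\delta)=\tilde Y(q+\delta)-Y(q)-DY(q)\delta$. By \eqref{close}, $R_0(0)=O(\tau'\tau^{-2m})$, and $DR_0(\delta)=O(\tau'\tau^{-m})$ for $|\delta|\le\tau^{-m}$. Since $m>2n$, for large $s_1$ the map $S_0\circ R_0$ is a contraction of the set of continuous $\delta$ with $\sup\tau^m|\delta|\le1$. Its fixed point gives $\tilde q=q+\delta$.

We have $\tilde q'-q'=O(\tau'\tau^{-m})$, and this is $o(1/s)$ by \eqref{bounded} applied to $\tau^{1-m}$. By \eqref{bounded} and \eqref{radial}, it follows that $s\tilde q'(s)\to(-\gamma,0,\dots,0)$.

\smallskip
\emph{Step 2: complex time.} Since $\tau'\log\tau\to0$, the flows of $Y$ and $\tilde Y$ starting at $q(s)$ and $\tilde q(s)$ exist for complex times of modulus at most $\log\tau$. They move these points by $o(1)$ and have differential $I+o(1)$. Hence, for large $T$, the functions $q$, $\tilde q$, $\Phi$ extend holomorphically to $\Omega_T$. As $s\to\infty$ we have, uniformly in $y$,
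\begin{equation}\label{ext}
\tilde q(t)=q(s)+o(1),\qquad s\tilde q'(t)\to(-\gamma,0,\dots,0),\qquad\Phi(t)=(I+o(1))\Phi(s).
\end{equation}
From $|X(z)|\le C|x|^r|z|$ we get $|p(t)|\le2|p(s)|$, so \eqref{close} holds on $\Omega_T$. Gronwall's inequality on vertical segments then shows that \eqref{qq} holds on $\Omega_T$ as well.

\smallskip
\emph{Step 3: the linear difference equation.} Put $M(t)=\Phi(t+1)\Phi(t)^{-1}=I+O(\tau')$ and $U_\infty=\lim U$. By \eqref{ext}, $U_\infty^{-1}\Phi(t)=(I+o(1))\Theta(s)$. So for large $T$ there is a unique factorization
\[
U_\infty^{-1}\Phi(t)=V(t)W(t)
\]
on $\Omega_T$, with $V$ lower triangular unipotent and $W$ upper triangular. Both factors are holomorphic, $V=I+o(1)$, and the diagonal entries $d_j$ of $W$ satisfy $|d_j(t)|\sim\exp\int^s\re\lambda_j$. The matrix $V(t+1)$ is the lower unipotent factor of $U_\infty^{-1}M(t)U_\infty V(t)=V(t)+O(\tau')$, so $V(t+1)=V(t)+O(\tau')$.

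The substitution $\delta=U_\infty V\eta$ transforms
\begin{equation}\label{lin}
\delta(t+1)-M(t)\delta(t)=h(t)
\end{equation}
into
\[
\eta(t+1)-W(t+1)W(t)^{-1}\eta(t)=V(t+1)^{-1}U_\infty^{-1}h(t).
\]
The matrix $W(t+1)W(t)^{-1}$ is upper triangular and equal to $I+O(\tau')$, with diagonal entries $d_j(t+1)/d_j(t)$. We solve for $\eta_n,\dots,\eta_1$ in turn, applying Lemma \ref{scalar} to $\eta_j$ with $\omega=s^{-m}\tau^{-3(j-1)}$. This gives a linear operator $S$ which assigns to each holomorphic $h$ with $|h|\le\tau'\tau^{-3n}s^{-m}$ a holomorphic solution of \eqref{lin} with $|\delta|\le Cs^{-m}$.

\smallskip
\emph{Step 4: the invariant curve.} The map $\psi=\tilde q+\delta$ satisfies $\psi(t+1)=F(\psi(t))$ exactly when \eqref{lin} holds with $h$ equal to
\[
R(\delta)=F(\tilde q+\delta)-\exp\tilde Y(\tilde q)-M\delta.
\]
Since $N\gamma>2m$, both $F-\exp\tilde Y$ and its differential are $O(\tau's^{-2m})$ at $\tilde q$. By \eqref{close} and \eqref{qq}, $D\tilde Y(\tilde q)-DY(q)=O(\tau'\tau^{-m})$. Comparing the two variational equations over unit time gives $D(\exp\tilde Y)(\tilde q)-M=O(\tau'\tau^{-m})$. Finally, $D^2F=O(\tau')$ near $\tilde q$, and $\tau\le s$. Hence
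\[
R(0)=O(\tau'\tau^{-m}s^{-m}),\qquad DR(\delta)=O(\tau'\tau^{-m})\quad\text{for }|\delta|\le s^{-m}.
\]
Now $\tau^{-m}\le T^{-1}\tau^{-3n}$ on $\Omega_T$. So for large $T$ the map $S\circ R$ is a contraction of the set of holomorphic $\delta$ on $\Omega_T$ with $\sup s^m|\delta|\le1$. Its fixed point gives $\psi$.

\smallskip
\emph{Step 5: injectivity.} The disc of radius $1/2$ about any point of $\Omega_{2T}$ lies in $\Omega_T$, so $\delta'=O(s^{-m})$ on $\Omega_{2T}$. By \eqref{ext}, if $T$ is large, then $\re\psi_1'<0$ and $|\im\psi_1-\theta|<1$ on $\Omega_{2T}$. As this domain is convex, integration along segments shows that $\psi_1$ is injective, and then so is $e^{\psi_1}$. Therefore $(e^{\psi_1},\psi_2,\dots,\psi_n)$ is a petal for $f$ on $\Omega_{2T}$, and by \eqref{ext} the argument of its first coordinate tends to $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyp}]
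Take $L$ from Proposition \ref{box} and put $N=(2m+1)(r+L+1)$. The solution $p$ given there satisfies $N\gamma>2m$ and $|p|^N=O(\tau^{-2m})$. So Proposition \ref{petal} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that (1) fails, and let $Z$ first be a connected component. Take $L$ from Proposition \ref{cone}, put $N=(2m+1)L$, and let $X$ be the Taylor polynomial of degree $N+k+1$ of the infinitesimal generator. We get a solution $p$ of exponent $\gamma\ge1/L$ such that $p/|p|\to v$ and $[v]\in Z$. After a unitary change of coordinates, $v=(1,0,\dots,0)$.

In the chart $z=(x,xu)$, the lifts of $f$ and $X$ have type $k$, and $f-\exp X=O(x^{N+k+1})$ by \eqref{gen1}. The lift of $p$ tends to the origin of the chart, and its first coordinate is $p_1\sim|p|$. Thus Proposition \ref{petal} applies, with $\tilde X=X$ and $\theta=0$. Projecting to $\C^n$, we obtain petals $\varphi_j$ with $\varphi_j/|\varphi_j|\to e^{i\pi\gamma j}v$. Since $0<\gamma\le1/k$, these limits are distinct for $0\le j<2k$. So the images are disjoint once each domain $\Omega$ is replaced by $\Omega+l$ for a large integer $l$.

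It remains to treat a single direction when $n=2$. If $\Char(f)$ is finite there is nothing to add. Otherwise $P(z)=g(z)z$, with $g$ homogeneous of degree $k$. We may assume that the direction is $[1:0]$. Write $g(1,w)=cw^\mu+O(w^{\mu+1})$, with $c\ne0$ and $0\le\mu\le k$, and put $e=k+2$ and $r=ek+\mu$. Under the substitution $z=(x^e,x^{e+1}u)$, the map $f$ lifts to
\[
\Bigl(x+\frac ce\,x^{r+1}u^\mu+O(x^{r+2}),\ \ u-\frac ce\,x^ru^{\mu+1}+O(x^{r+1})\Bigr).
\]
A curve of fixed points of the lift through the origin, other than $\{x=0\}$, would project to a curve of fixed points of $f$ tangent to $[1:0]$. So Theorem \ref{hyp} applies to the lift, with some $\theta$ and some exponent $\gamma_0\le1/r$. After restricting to $\Omega+l$, the first coordinate $x$ of each petal stays in a narrow sector, so $x^e$ is injective. The first $2k$ petals therefore project to petals as in (2), with $v=(\exp(ie\theta),0)$ and $\gamma=e\gamma_0\le1/k$.
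\end{proof}

Corollary \ref{cormain} follows, since alternative (1) cannot occur at an isolated fixed point.

\end{document}
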